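\documentclass[aps,prl,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title{Exact Rayleigh--Taylor mixing layers with Kolmogorov scaling
and prescribed intermittency}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Simulations indicate that three-dimensional Rayleigh--Taylor turbulence
carries a Kolmogorov cascade with the intermittency of homogeneous
turbulence. We ask whether the inviscid Boussinesq equations possess such
flows, and whether they single them out. We construct statistically
self-similar ensembles of continuous weak solutions that start from rest at
a flat interface and satisfy the global energy inequality. They have
quadratic growth, the four-fifths and Yaglom laws, and ultimate-state heat
transport. Their velocity and temperature exponents can be prescribed at all
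orders, within a class containing the Kolmogorov and She--L\'ev\^eque values.
The observed scaling laws are therefore realized by exact solutions, but their
universality does not follow from the inviscid equations and these balances.
\end{abstract}

\maketitle

A heavy fluid resting on a lighter one overturns and mixes with it. The
resulting Rayleigh--Taylor (RT) turbulence accelerates flames in supernovae,
degrades implosions in inertial fusion and shapes clouds \cite{reviews}.

In Chertkov's phenomenology \cite{chertkov}, buoyancy drives the largest
eddies and the smaller ones follow the Kolmogorov--Obukhov laws. Other
scenarios have been proposed \cite{other}. Boffetta, Mazzino, Musacchio and
Vozella \cite{bmmv} found numerically Kolmogorov spectra, the four-fifths law
and ultimate-state heat transport. Their anomalous exponents matched those of
Navier--Stokes turbulence, which suggests universality. The third-order
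balance was studied further in \cite{soulard}.

Much less is known about exact solutions. Weak solutions with quadratic growth
were constructed in \cite{gks,gk}, and locally dissipative ones in
\cite{local}. They are discontinuous and come with no information on scaling
exponents. Flows with any H\"older exponent below $1/3$ are known for the
Euler equations \cite{isett,bdsv}, also from a vortex sheet \cite{epp}, and
for the Boussinesq equations with smooth periodic data \cite{mny}.
Intermittent Euler flows are constructed in \cite{nv}, and random increments
with prescribed exponents in \cite{increments}. None of these is an RT mixing
layer.

This work has two aims. The first is to construct RT layers that obey
Chertkov's scaling. To our knowledge, even continuous mixing solutions from
the flat interface were not known. The second is to find out how far the
equations constrain intermittency. We show that an infinite-dimensional
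family of exponents occurs, with the same large-scale behavior.

We study the Boussinesq equations without viscosity or diffusivity. In units
where the temperature jump is $\theta_0=2$ and $Ag=1$, with $A$ the Atwood
number, they read
\begin{equation}
\partial_t v+v\cdot\nabla v=-\nabla\Pi+Te_3,\qquad
\partial_tT+v\cdot\nabla T=0,\qquad \nabla\cdot v=0 .
\label{eq:B}
\end{equation}
Weak solutions satisfy the conservation form of (\ref{eq:B}) as
distributions. At $t=0$ we take $v=0$ and $T=-\sgn z$, where $z=x_3$. The
problem is invariant under
\begin{equation}
(v,T)(x,t)\mapsto(\mu^{-1}v,T)(\mu^2x,\mu t),\qquad\mu>0 .
\label{eq:scale}
\end{equation}
The layer is expected to have full width $h=\alpha t^2$, and the
phenomenology gives
\begin{equation}
\delta_rv\sim t^{1/3}r^{1/3},\qquad \delta_rT\sim t^{-2/3}r^{1/3}.
\label{eq:chertkov}
\end{equation}
Here $\delta_rv$ is the longitudinal increment. An overbar denotes a
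horizontal mean. The kinetic energy and the released potential energy are
$E_K=\frac12\int\overline{|v|^2}\,dz$ and
$E_P=\int z(\overline T+\sgn z)\,dz$. The layer average
$\langle\cdot\rangle$ is the mean over the ensemble and over the direction of
the separation, integrated over all $z$ and divided by $h$.

Fix $\eta\in[1/4,1/3]$ and put
\begin{equation}
\gamma=\frac{\eta}{1-\eta},\qquad \vartheta=1-2\gamma,\qquad
Z_p=\min\Big\{\frac{p}{3-2\eta},\;1+\eta(p-3)\Big\}.
\label{eq:Z}
\end{equation}
Thus $1/3\le\gamma\le1/2$ and $0\le\vartheta\le1/3$. We call a function
$\zeta_p$, $p\ge0$, \emph{allowed} if it is concave and nondecreasing, if
$\zeta_0=0$, $\zeta_p\le Z_p$ and $\zeta_3\ge3/5+\vartheta$, and if its
tangent lines $bp+c$ have $c\le2$. In multifractal language \cite{frisch},
the last condition excludes structures sparser than filaments.

Every concave nondecreasing function with $\zeta_0=0$, $\zeta_3=1$,
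$\zeta'_0\le2/5$, $\zeta'_3\ge1/4$ and $c\le2$ is allowed, with
$\eta=\zeta'_3$. Examples are $p/3$ and the She--L\'ev\^eque exponents
$p/9+2-2(2/3)^{p/3}$ \cite{sl}, a standard fit to Navier--Stokes data, for
which $\zeta_0'\simeq0.381$ and $\zeta_3'\simeq0.291$. Their saturating
versions $\min(\zeta_p,c)$, $1\le c\le2$, are allowed too.

\medskip\noindent\textbf{Theorem.}
{\it Let $\alpha,\Theta>0$ with $\alpha+\Theta<1$, let $\zeta_p$ and $\xi_p$
be allowed for the same $\eta$, and let $\delta_0>0$. There is a random weak
solution of the RT problem on $\mathbb R^3\times[0,\infty)$ whose law is
invariant under (\ref{eq:scale}) and under horizontal translations and
rotations, and which has the following properties, with $h=\alpha t^2$.

(i) Each realization is continuous for $t>0$ and horizontally periodic at
each time. It satisfies $|v|\le Ct$, $|T|\le1+\delta_0$ and $E_K(t)<E_P(t)$
for all $t>0$. For $|z|\ge(1+\delta_0)h/2$ it is irrotational and
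$T=-\sgn z$.

(ii) The mean temperature is within $\delta_0$ of the linear profile of width
$h$. For the ensemble means, $E_P/h^2$, $E_K/E_P$ and $\langle1-T^2\rangle$
are constants within $\delta_0$ of $1/12$, $\alpha/(1-\Theta)$ and
$2\Theta/3$.

(iii) The mean dissipation rates $\epsilon\propto t$ of energy and
$\epsilon_T\propto t^{-1}$ of $T^2/2$ are positive. As $r/h\to0$,
\begin{equation}
\langle(\delta_rv)^3\rangle=-\tfrac45\epsilon r\,(1+o(1)),\qquad
\langle\delta_rv(\delta_rT)^2\rangle=-\tfrac43\epsilon_Tr\,(1+o(1)).
\label{eq:laws}
\end{equation}

(iv) For every $p>0$, as $r/h\to0$,
\begin{equation}
\langle|\delta_rv|^p\rangle=t^p\,(r/h)^{\zeta_p+o(1)},\qquad
\langle|\delta_rT|^p\rangle=(r/h)^{\xi_p+o(1)} .
\label{eq:exponents}
\end{equation}

(v) If $\eta=1/3$ and $\zeta_p=\xi_p=p/3$, then every realization also obeys
the pointwise bounds $|\delta_rv|\le C_\sigma t(r/h)^\sigma$ and
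$|\delta_rT|\le C_\sigma(r/h)^\sigma$ for all $\sigma\in(0,1/3)$.}
\medskip

Case (v) is (\ref{eq:chertkov}), with both its spatial and its temporal
exponents. By (\ref{eq:laws}), the velocity bound cannot hold with
$\sigma>1/3$. The number $\Theta$ is the usual molecular mixing fraction.

The theorem concerns the inviscid equations. We do not show that these
solutions are limits of viscous ones, so universality in that limit remains
open. The energy inequality in (i) is the admissibility condition of
\cite{gks,gk}. It is weaker than the local one of \cite{local}: our
dissipation is positive in the mean, and each realization comes briefly to
rest once per doubling of time. We obtain the maximum principle only up to
$\delta_0$.

We first develop a method for correcting an approximate solution, at a cost
in regularity measured by $Z_p$. It is a form of convex integration
\cite{ds}. We borrow the slicing into exact solutions from \cite{isett,bdsv}
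and the use of one wave direction at a time from \cite{gr}. Concentration of
errors in time was used in \cite{dh}. Our waves evolve freely, by the
short-wave equations of \cite{lh} with buoyancy added, so that large errors
arise only while they are switched on or off.

We work with horizontal period $2\pi$ and write $U=(v,T)$. A flux is a smooth
$4\times3$ matrix field $R$ that decays exponentially in $z$, with
$(\nabla\cdot R)_i=\partial_jR_{ij}$. Let
$\cB(U)=\partial_tU+v\cdot\nabla U-Te_3$, and let $\equiv$ denote equality up
to a gradient in the first three components. Then (\ref{eq:B}) is
$\cB(U)\equiv0$.

All smooth fields $U$ below are \emph{confined} to a slab $|z|\le H$. This
means that $\nabla\cdot v=0$, $\int v=0$ and $\int(T+\sgn z)=0$, and that
outside the slab $T=-\sgn z$ while $v$ is irrotational and decaying. In the
exterior $v$ is then harmonic with zero horizontal mean, and it decays
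exponentially. Constants $C$ may depend on bounds for $H$ and $\sup|U|$. We
write $\cR=\nabla\Delta^{-1}$, so that $(\cR D)_{ij}=\partial_j\Delta^{-1}D_i$.

For $\lambda\ge2$ we use the Gevrey norm
\begin{equation}
\|f\|_\lambda=\sum_{n\ge0}\frac{1}{\lambda^n\,n!^2}\max_{|\beta|=n}
\Big(\sup|\partial^\beta f|+\lambda^{-1/2}[\partial^\beta f]_{C^{1/2}}\Big),
\end{equation}
which decreases with $\lambda$. Spatial cutoffs and profiles are taken in the
Gevrey class $3/2$. Four standard facts are needed.

(a) By the Leibniz rule, $\|f_1f_2\|_\lambda\le\|f_1\|_\lambda\|f_2\|_\lambda$.
Also $\|\nabla f\|_{(1+1/m)\lambda}\le Cm^2\lambda\|f\|_\lambda$ for $m\ge1$.

(b) The kernel of $\partial_i\partial_j\Delta^{-1}$ is of Calder\'on--Zygmund
type and decays exponentially. Splitting it at distance $1/\lambda$, and using
the Schauder estimate for the seminorm, gives
$\|\partial_i\partial_j\Delta^{-1}f\|_\lambda\le C\ln\lambda\,\|f\|_\lambda$.
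If $f$ is supported in the slab and has zero integral, then $\cR f$ decays
exponentially and $\|\cR f\|_\lambda\le C\|f\|_\lambda$.

(c) Let $(\partial_t+v\cdot\nabla)f=G$ and
$\|\nabla v(t)\|_{\lambda(t)}\le\omega$, where
$\lambda(t)=\lambda e^{C\omega t}$. Then
\[
\|f(t)\|_{\lambda(t)}\le\|f(0)\|_\lambda+\int_0^t\|G(s)\|_{\lambda(s)}\,ds ,
\]
and likewise backward in time. To see this, differentiate $n$ times. The term
with $j\ge1$ derivatives on $v$ and $m=n-j+1$ on $f$ has relative weight
$\binom nj^{-1}m^2/j^2\le m$. It is absorbed by the growth of $\lambda(t)$, as
is the stretching of the H\"older seminorm.

(d) Let $\|\nabla U(0)\|_\lambda\le\omega$ with $\omega\ge1$, and let $F$ be
supported in the slab with $\|\nabla^2F\|_\lambda\le\omega^2$. Then
$\cB(U)\equiv-\nabla\cdot F$ has a unique smooth solution for
$|t|\le1/(C\omega\ln\lambda)$, and $\|\nabla U\|_{2\lambda}\le2\omega$. Local
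existence and continuation under a gradient bound are classical \cite{mb}. The
bound follows from (c) applied to $\nabla U$, whose material derivative has
norm at most $C\omega^2\ln\lambda$ by (a) and (b). Confinement persists by the
vorticity equation, with $H$ growing at speed at most $\sup|v|$.

To a large rate $\omega$ we attach the numbers
\begin{equation}
L=\ln\omega,\qquad B=e^{L^{1/4}},\qquad M=e^{L^{1/2}},\qquad
\tau=\frac{1}{B\omega}.
\end{equation}
For any fixed $C$ we have $L^C\ll B$, $B^C\ll M$ and $M^C\ll\omega$. The sign
$\lesssim$ denotes inequality up to a factor $L^C$. Norm indices will be at
most $\omega^C$, so the logarithm in (b) is such a factor. For a flux $S$, we
write $\hat S$ for $S$ with the trace of its upper $3\times3$ block removed.

\medskip\noindent\textbf{Lemma 1.}
{\it On an interval of length $\tau$, let $\cB(U)-\cB(V)\equiv\nabla\cdot R$
and $\|\nabla U\|_\lambda+\|\nabla V\|_\lambda\lesssim\omega$. Suppose that
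$D=U-V$ satisfies $D\equiv\nabla\cdot S_0$ at one endpoint. Then
$D=\nabla\cdot S$ for a flux with $\hat S=\hat S_0$ at that endpoint and
\begin{equation}
\|D_t\hat S-\hat R\|_{2\lambda}\lesssim\omega\|\hat S\|_{2\lambda},\qquad
\|\cR D\|_{2\lambda}\lesssim\|\hat S\|_{2\lambda}
\lesssim\|S_0\|_\lambda+\tau\sup\|R\|_\lambda ,
\label{eq:stab}
\end{equation}
where $D_t$ is the material derivative of $V$.}

\emph{Proof.} We have
$D_tD_i=\partial_j(R_{ij}-q\delta_{ij})-D_l\partial_lU_i+\delta_{i3}D_4$,
with $j,l\le3$. Since $\int D=0$, the pressure difference $q$ has equal
limits at $z=\pm\infty$, which we set to zero. Absorb the initial gradient
into the trace of $S_0$, put $E=\cR D$, and solve
\[
D_tS_{ij}=R_{ij}-q\delta_{ij}+S_{il}\partial_lV_j
-(E_{lj}-E_{jl})\partial_lU_i+\delta_{i3}E_{4j}.
\]
Taking the divergence gives $D_t(\nabla\cdot S-D)=0$, so $D=\nabla\cdot S$.
Incompressibility gives
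$\frac13\Delta\operatorname{tr}S=-\partial_l\partial_j\hat S_{lj}$. By (b),
the norms of $S$ and of $E=\cR\nabla\cdot S$ are therefore $\lesssim$ that of
$\hat S$, at every index in $[\lambda,2\lambda]$. The pressure drops out of
the equation for $\hat S$, which proves the first inequality at every such
index. The last follows from (c) and Gronwall's lemma, because
$L^C\omega\tau\ll1$. $\square$
\medskip

Suppose that $\cB(V)\equiv\nabla\cdot R$ and
$\|\nabla V\|_{\lambda/4}\le\omega/2$. To \emph{slice} $V$, take times $t_i$
spaced by $\tau$ and let $U^i$ be the exact solution with $U^i(t_i)=V(t_i)$.
By (d) and Lemma 1, on $[t_i,t_{i+1}]$ both $U=U^i$ and $U=U^{i+1}$ satisfy
\begin{equation}
\|\nabla U\|_\lambda\le\omega,\qquad
\|\cR(U-V)\|_\lambda\lesssim\tau\sup_{[t_i,t_{i+1}]}\|R\|_{\lambda/4}.
\label{eq:slice}
\end{equation}

This motivates a definition. A \emph{gap} with parameters
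$(\omega,\lambda,a)$ is a pair of exact solutions $U^\pm$ on an interval of
length $\tau$ such that
\begin{gather}
\|\nabla U^\pm\|_\lambda\le\omega,\qquad
\|\cR(U^+-U^-)\|_\lambda\le a^2\tau, \label{eq:gap1}\\
a\lambda\le B^2M^{-\gamma}\omega,\qquad
\omega^{-2}\le a\le\omega^{-1/6}. \label{eq:gap2}
\end{gather}
Its \emph{broken solution} equals $U^-$ on the first half of the interval and
$U^+$ on the second. We shall bridge the jump with waves of amplitude $a$. In
the next two lemmas the interval is $[0,\tau]$, $\omega$ is large, and
$\|\cdot\|$ stands for $\|\cdot\|_{L^C\lambda}$, where $C$ may increase a
bounded number of times. A derivative then costs a factor $\lesssim\lambda$.

Let $d_1,\dots,d_6$ be the vectors $e_1\pm e_2$, $e_1\pm e_3$, $e_2\pm e_3$,
and let $n_j$ be the coordinate vector orthogonal to $d_j$. The next lemma
lets us place the waves inside the layer, although the velocity extends
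outside it.

\medskip\noindent\textbf{Lemma 2.}
{\it Given a gap and $\tau_1\in[\tau/24,\tau]$, there are four-component
fields $X^0_j$, with velocity parts $u^0_j\parallel d_j$, supported in
$|z|\le H+3L^{-3}$, such that $\|X_j^0\|\lesssim a$ and}
\begin{equation}
(U^+-U^-)(0)\equiv-\tau_1\nabla\cdot\sum_{j=1}^6X_j^0\otimes u_j^0 .
\label{eq:decomp}
\end{equation}

\emph{Proof.} Let $D=(U^+-U^-)(0)$ and $E=\cR D$. Put
$S^0_{ij}=E_{ij}+E_{ji}$ for $i\le3$, and $S^0_{4j}=E_{4j}$. Then
$\nabla\cdot S^0=D$. For $|z|>H$ the field $S^0$ is biharmonic and has zero
horizontal mean. Let $\psi_1(z)$ equal one for $|z|\le H+L^{-3}$ and vanish
for $|z|\ge H+2L^{-3}$. By interior elliptic estimates,
$G=\nabla\cdot((1-\psi_1)S^0)$ satisfies $\|G\|_{L^C}\lesssim a^2\tau$.
Derivatives of $G$ thus cost only powers of $L$.

Write $\partial'=(\partial_1,\partial_2,0,0)$,
$\Delta'=\partial_1^2+\partial_2^2$ and $\delta'=\mathrm{diag}(1,1,0)$. The
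field $G'=G-(\nabla\Delta'^{-1}\partial'\cdot G,0)$ vanishes for
$|z|\ge H+2L^{-3}$, since there $G=D$ is a gradient. With
$\Psi=\Delta'^{-1}G'$, the flux
\[
S^1_{ij}=\partial'_j\Psi_i+\partial'_i\Psi_j
-\delta'_{ij}(\partial_1\Psi_1+\partial_2\Psi_2+\partial_3\Psi_3)
\]
has divergence $G'$ and vanishes in the same region. Hence
$S=\psi_1S^0+S^1$ has a symmetric upper block, and it satisfies
$\nabla\cdot S\equiv D$ and $\|S\|\lesssim a^2\tau$.

The matrices $d_j\otimes d_j$ form a basis of the symmetric matrices and sum
to $4I$. Write the upper block of $S$ as $\sum_js_jd_j\otimes d_j$, and choose
$\rho^2=L^Ca^2\tau\ge2\max_j\|s_j\|$. Let $\psi_2(z)$ equal one for
$|z|\le H+2L^{-3}$ and vanish for $|z|\ge H+3L^{-3}$. Set
\[
X_j^0=\tau_1^{-1/2}\Big(\psi_2\sqrt{\rho^2-s_j}\;d_j,\;
-\frac{S_{4l}(d_j)_l}{4\sqrt{\rho^2-s_j}}\Big).
\]
The binomial series and (a) give $\|X^0_j\|\lesssim a$. Finally
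$\tau_1\sum_jX_j^0\otimes u_j^0=-S+4\rho^2\psi_2^2I$, and the last term
contributes a gradient. $\square$

\medskip\noindent\textbf{Lemma 3.}
{\it The broken solution of a gap can be changed, away from the endpoints,
into a field that is exact except for jumps at the centers of finitely many
new gaps. Their intervals have disjoint interiors, and they are of three
kinds:
\begin{equation}
\begin{array}{c|ccc}
 &\quad\omega'/\omega\quad&a'/a&\quad\text{total length}/\tau\\ \hline
1&BM&BM^{-\gamma}&\le CM^{-\vartheta}\\
2&BM&B^2M^{-(1+\gamma)/2}&\le1\\
3&B^{1/4}&B^{-1/4}&\le B^{-1/4}
\end{array}
\label{eq:table}
\end{equation}
The change $Y$ satisfies $|Y|\lesssim a$ and $|\nabla Y|\le CBM\omega$, and
$H$ increases by at most $L^{-2}$.}

\emph{Proof.} Divide $[0,\tau/2]$ into six equal slots. Let $\chi_j(t)$ be
translates of one cutoff, with $\chi_j$ supported in slot $j$. It equals one
there except on two ramps of length $M^{-\vartheta}\tau/48$, where
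$|\dot\chi_j|\le CM^\vartheta/\tau$. Apply Lemma 2 with
$\tau_1=\int\chi_j^2dt$.

We first find a slow flow and wave amplitudes that are consistent with each
other. Given a flux $F$ supported in $|z|\le H+4L^{-3}$, with
$\|F\|\lesssim a^2$, solve
\begin{equation}
\cB(\tilde U)\equiv-\nabla\cdot F,\qquad \tilde U(0)=U^-(0).
\end{equation}
Fact (d) applies, because $L^Ca\lambda\le\omega$. Thus
$\|\nabla\tilde U\|\le2\omega$, and Lemma 1 gives
$\|\tilde U-U^-\|\lesssim\lambda a^2\tau\le a$. Let $D_t$ be the material
derivative of $\tilde U=(\tilde v,\tilde T)$. Define phases by $D_t\Phi_j=0$
and $\Phi_j(0)=n_j\cdot x$, and put $k_j=\nabla\Phi_j$. Define amplitudes
$X_j$, with velocity parts $u_j$, by $X_j(0)=X_j^0$ and (omitting $j$)
\begin{equation}
D_tX+u\cdot\nabla\tilde U-X_4e_3=q\,(k,0),\qquad
q=\frac{2k\cdot(u\cdot\nabla\tilde v)-k_3X_4}{|k|^2}.
\label{eq:kelvin}
\end{equation}
Since $D_tk_i=-k_l\partial_i\tilde v_l$, this choice of $q$ preserves
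$u\cdot k=0$. By (c), $\|k_j-n_j\|\lesssim1/B$, so $\|\,|k|^{-2}\|\le C$.
Again by (c), $\|X\|\lesssim a$ and $\|D_tX\|+\|q\|\lesssim a\omega$. Supports
move by at most $C\tau$. The flux
\[
\cT F=\sum_j\chi_j^2\,X_j\otimes u_j
\]
therefore has the properties assumed of $F$.

Suppose two fluxes differ by $\rho$ in norm. By Lemma 1 their slow flows
differ by $\lesssim\lambda\tau\rho$, and the gradients of these differ by
$\lesssim\lambda^2\tau\rho$. Subtract the transport equations and use (c). The
differences of $k$ and of $X/a$ are then $\lesssim\lambda^2\tau^2\rho$. So the
images under $\cT$ differ by
$\lesssim(a\lambda\tau)^2\rho\le M^{-1/2}\rho$, by (\ref{eq:gap2}) and
$\gamma\ge1/3$. We fix $F=\cT^4(0)$, and obtain
\begin{equation}
\|\cT F-F\|\lesssim a^2M^{-2}.
\label{eq:picard}
\end{equation}

For $t\ge\tau/2$ we have $F=0$, so $\tilde U$ is exact there. It is also
close to $U^+$. Indeed, let
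$P(t)=\sum_j(\int_t^\tau\chi_j^2)\,X_j\otimes u_j$, so that
$\|D_tP+\cT F\|\lesssim a^2\omega\tau$. By (\ref{eq:decomp}), Lemma 1 applies
to $U^+-\tilde U$ with $R=F$ and $S_0=-P(0)$. Then (\ref{eq:stab}) and
(\ref{eq:picard}) give $\|D_t(\hat S+\hat P)\|\lesssim a^2/B$. Since
$\hat S+\hat P$ vanishes initially and $P=0$ for $t\ge\tau/2$,
\begin{equation}
\|\cR(U^+-\tilde U)\|\lesssim a^2\tau/B\qquad(\tau/2\le t\le\tau).
\label{eq:miss}
\end{equation}

We now add the waves. Let $\Lambda=\lceil M\omega/a\rceil$, so that
$\Lambda\le\omega^4$ and $\lambda/\Lambda\le B^2M^{-1-\gamma}$. Let $Q$ be the
flux with upper block $(u\otimes k-k\otimes u)/|k|^2$ and last row
$X_4k/|k|^2$. Then $Qk=X$. In each slot put $V=\tilde U+W$, where
\begin{equation}
W=\frac{\sqrt2\chi}{\Lambda}\nabla\cdot(Q\sin\Lambda\Phi)
=\sqrt2\chi\Big(X\cos\Lambda\Phi
+\frac{\nabla\cdot Q}{\Lambda}\sin\Lambda\Phi\Big),
\end{equation}
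and put $V=\tilde U$ for $t\ge\tau/2$. The velocity part $w$ of $W$ is
solenoidal, and $V$ is confined. From
$\nabla e^{i\Lambda\Phi}=i\Lambda k\,e^{i\Lambda\Phi}$ and (a) we get
$\|e^{i\Lambda\Phi}\|_{C\Lambda}\le C$. Hence $|W|\lesssim a$ and
$\|\nabla V\|_{C\Lambda}\lesssim M\omega$. The residual is
\[
\cB(V)\equiv\big(D_tW+w\cdot\nabla\tilde U-W_4e_3\big)
+\nabla\cdot(W\otimes w-F).
\]
Its terms are as follows.

The term with $\dot\chi$ is the divergence of a flux of size
$\lesssim a|\dot\chi|/\Lambda\lesssim a^2BM^{-2\gamma}$. It is present only on
the ramps.

By (\ref{eq:kelvin}), the remaining cosine terms in the first bracket sum to
$\sqrt2\chi q\,k\cos\Lambda\Phi\equiv
-\sqrt2\chi\Lambda^{-1}\nabla q\,\sin\Lambda\Phi$. The rest of that bracket is
thus $\equiv f\sin\Lambda\Phi$, with
$\|f\|\lesssim a\omega\lambda/\Lambda\le a^2\lambda$.

The product $W\otimes w$ equals $\cT F+\chi^2X\otimes u\cos2\Lambda\Phi$, up
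to a flux of size $\lesssim a^2\lambda/\Lambda$. The difference $\cT F-F$ is
bounded by (\ref{eq:picard}). Because $u\cdot k=0$, the divergence of the
second harmonic is $f\cos2\Lambda\Phi$, with $\|f\|\lesssim a^2\lambda$.

The two oscillating remainders have compact support and zero integral. To
write them as divergences, use
\[
fe^{i\Lambda\Phi}=\nabla\cdot\Big(\frac{f\otimes k}{i\Lambda|k|^2}
e^{i\Lambda\Phi}\Big)
-\nabla\cdot\Big(\frac{f\otimes k}{i\Lambda|k|^2}\Big)e^{i\Lambda\Phi},
\]
and the same identity with $2\Lambda$. Repeat it $m=\lceil L\rceil$ times.
By (a), each repetition multiplies the amplitude by at most
$L^C\lambda/\Lambda\le M^{-1/2}$ and the norm index by $1+1/m$. The last
amplitude is at most $\|f\|/\Lambda$, and we apply $\cR$ to the last term,
using (b). The resulting fluxes have size $\lesssim a^2\lambda/\Lambda$.
Altogether $\cB(V)\equiv\nabla\cdot R$, with
\begin{equation}
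\|R\|_{C\Lambda}\lesssim
\begin{cases}
a^2BM^{-2\gamma}&\text{on the ramps},\\
a^2B^2M^{-1-\gamma}&\text{elsewhere}.
\end{cases}
\label{eq:res}
\end{equation}

Slice $V$ from $t=0$ until just after $\tau/2$, with $\omega'=BM\omega$ and
$\lambda'=B\Lambda$. The first exact solution is $U^-$, and the last continues
as $\tilde U$. Slices that meet a ramp are of kind 1 and the others are of
kind 2. By (\ref{eq:slice}) and (\ref{eq:res}) they satisfy (\ref{eq:gap1}).
The length bound for kind 1 holds because $\tau'\le\tau/M$. On a final
subinterval, $(\tilde U,U^+)$ forms one gap of kind 3, with
$\lambda'=B^{1/4}\lambda$. It satisfies (\ref{eq:gap1}) by (\ref{eq:miss}),
since $a'^2\tau'\ge a^2\tau B^{-3/4}/2$.

It remains to check (\ref{eq:gap2}). In all cases $B\le B'\le2B$ and
$M\le M'\le CM$. For kinds 1 and 2 we have
$a'\lambda'/\omega'\le2a'/a\le2BM^{-\gamma}$, while for kind 3 this ratio
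decreases by the factor $B^{1/4}$. Also $a\omega$ does not decrease and
$a\omega^{1/6}$ does not increase. Finally, each new exact solution differs
from $U^-$ by $\lesssim a$ on its interval, which gives the bound on $Y$.
$\square$
\medskip

We apply Lemma 3 to every gap, generation after generation. Along any line of
descent $L$ grows by at least one at each step, and $L^Ca$ at least halves.
The total changes of $H$ and of $U$ are therefore small, and the constants
stay uniform. The broken solutions converge uniformly and their jumps tend to
zero, so the limit $U$ is continuous. Against a smooth test function, the
jumps of one generation contribute at most $C\sum a^2\tau\le C\sup a^2\to0$.
Thus $U$ is a weak solution. If the initial gaps come from slicing $V$, with
the last bound in (\ref{eq:slice}) at most $a^2\tau/2$, then
\begin{equation}
|U-V|\lesssim a\quad\text{on each initial gap}.
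\label{eq:close}
\end{equation}

To measure regularity, give each gap the weight
$\tau(a^{1-\sigma}\omega^\sigma)^p$, where $0<p\sigma<Z_p$. By
(\ref{eq:table}), the total weight of its children divided by its own weight
is at most
\begin{equation}
M^{-\vartheta-\gamma p(1-\sigma)+p\sigma+o(1)}
+M^{-p(1-\sigma)(1+\gamma)/2+p\sigma+o(1)}+B^{-1/4}.
\label{eq:ratio}
\end{equation}
The first exponent is negative when $p\sigma<1+\eta(p-3)$, and the second when
$\sigma<1/(3-2\eta)$. This is the origin of $Z_p$. The ratio is thus below
$1/2$ once $\omega$ exceeds a threshold depending on $p$ and $\sigma$.

By interpolation,
$\|Y\|_{C^{\sigma'}}\le Ca^{1-\sigma}\omega^\sigma$ for $\sigma'<\sigma$, and
the same holds for the change made by the initial slicing. Suppose that only
finitely many initial gaps lie below any given rate, and that their weights
are summable whenever $p\sigma<Z_p$. Then the total weight of a generation
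eventually decays geometrically. Gaps in one generation do not overlap, so
summing over generations gives
\begin{equation}
\int\|U-V\|_{C^\sigma}^p\,dt<\infty\qquad\text{whenever }0<p\sigma<Z_p .
\label{eq:reg}
\end{equation}
For $\sigma<\eta$, the quantity $a^{1-\sigma}\omega^\sigma$ itself at least
halves from parent to child at large $\omega$. If it is bounded on the initial
gaps for all such $\sigma$, then
\begin{equation}
\sup_t\|U-V\|_{C^\sigma}<\infty\qquad(0<\sigma<\eta).
\label{eq:holder}
\end{equation}

We now apply the method, beginning with the growth of the layer. It is enough
to construct the flow for $1\le t\le2$, from a stratified state at rest to the
same state dilated by four. The mean heat flux will be that of the
self-similar profiles of \cite{gk}, and it will be carried by thin vertical
fingers.

Let $T_0(s)$ equal $-s$ for $|s|\le1$ and $-\sgn s$ otherwise. For a small
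$\delta$, choose an odd profile $T_*$ with $-1-2\delta\le T_*'\le0$ and
$T_*=-\sgn s$ for $|s|\ge1-\delta$. Put
$\Gamma(s)=\int_{-1}^ss'\,T_*'(s')\,ds'$. It vanishes for $|s|\ge1-\delta$,
and $0\le\Gamma\le(1+2\delta)(1-s^2)/2$ on $[-1,1]$. As $\delta\to0$ we have
$T_*\to T_0$ and $\Gamma\to(1-T_0^2)/2$ uniformly.

The function $\sgn(\cos y+\sin\frac{\pi T_0(s)}2)-T_0(s)$ has zero mean in
$y$ and variance $1-T_0^2$. Let $\phi(s,y)$ be a mollification of it, at a
scale below $\delta$, so fine that
$|\overline{\phi^2}/(1-s^2)-1|\le\delta$ for $|s|\le1-\delta/2$.

Choose a smooth half-width $\ell(t)$ equal to $\alpha/2$ on $[1,1+2\delta]$
and to $2\alpha$ on $[2-2\delta,2]$, with
$0\le\dot\ell\le(1+C\delta)\alpha t$. Choose $\chi(t)\in[0,1]$ equal to one on
$[1+2\delta,2-2\delta]$ and to zero outside $[1+\delta,2-\delta]$. With
$s=z/\ell$, $y=Nx_1$ and $N$ a large integer, define $V$ by
\begin{equation}
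V_4=T_*+\sqrt{1-\Theta}\,\chi\phi,\qquad
V_3=\frac{\dot\ell\,\Gamma\phi}{\sqrt{1-\Theta}\;\overline{\phi^2}},\qquad
V_2=0,\qquad V_1=-\frac1N\,\partial_z\partial_y^{-1}V_3 .
\label{eq:fingers}
\end{equation}
Here $V_3=0$ where $\Gamma=0$, and $\partial_y^{-1}$ is the primitive with
zero mean. This field is confined, and $|V_4|\le1+C\delta$ by convexity.

The residual $\cB(V)$ is a function of $(y,z,t)$ with bounds independent of
$N$. Its oscillating part is therefore $\partial_1$ of a field of size $C/N$.
The mean of its last component is
$\partial_tT_*+\partial_z(\dot\ell\,\Gamma)=0$. The mean of the third is a
gradient, and the mean of the first is $\partial_z\overline{V_1V_3}$, with
$V_1=O(1/N)$. So $\cB(V)\equiv\nabla\cdot R$, with $\|R\|_{CN}\le C/N$ and
$\|\nabla V\|_{CN}\le CN$. Slicing gives finitely many gaps, with
$\omega=\lambda=CN$ and $a=N^{-1/3}$.

Below we add to $V$, during the initial rest interval, further structures of
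arbitrarily small amplitude. Let $U$ be the weak solution obtained from the
resulting field. By (\ref{eq:close}), it is uniformly as close to
(\ref{eq:fingers}) as we wish. The same is true of the energies, because the
exterior velocity decays exponentially. Up to errors that vanish as we take
$\delta$ small and then $N$ large, we have $\ell=h/2$ and
\begin{equation}
E_P=\frac{\ell^2}{3},\qquad
E_K=\frac{\ell\dot\ell^2}{6(1-\Theta)},\qquad
\int(1-\overline{T^2})\,dz=\frac43\ell\,\big[1-(1-\Theta)\chi^2\big].
\label{eq:bulk}
\end{equation}
In particular $E_K/E_P\le\alpha/(1-\Theta)+o(1)<1$ at all times.

Extend $U$ to all $t>0$ by $v(4x,2t)=2v(x,t)$ and $T(4x,2t)=T(x,t)$. The
pieces match at the times $2^n$, where the fluid is at rest and horizontally
uniform. The initial data are attained, since $|v|\le Ct$ and $T=-\sgn z$ for
$|z|\ge Ct^2$. On each interval $[2^n,2^{n+1}]$ apply an independent
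horizontal translation, uniform over a period. Then apply a uniform rotation
about the vertical, and the map (\ref{eq:scale}) with $\ln\mu$ uniform on
$[0,\ln2]$. The resulting law has the stated invariances. Its averages are
rescaled averages of $U$ over $1\le t\le2$ with weight $dt/(t\ln2)$. Since
$\dot\ell\to\alpha t$ and $\chi\to1$ in $L^2(1,2)$, (\ref{eq:bulk}) proves
(i) and (ii).

The range of $\alpha$ is optimal up to its endpoint, by the Cauchy--Schwarz
argument used in \cite{kmw}. For a linear profile, $E_P=h^2/12$ and the
temperature variance is $2(1-\Theta)/3$. Since
$\dot E_P=h\langle v_3T\rangle$, we get
$\dot E_P^2\le\frac43(1-\Theta)hE_K$. This says that
$E_K/E_P\ge\alpha/(1-\Theta)$, so the energy inequality requires
$\alpha+\Theta\le1$.

We turn to the flux through scales. Write
$[\,\cdot\,]=h\langle\cdot\rangle$. The mean dissipation rates are defined by
the global balances
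\[
h\epsilon=\frac{d}{dt}(E_P-E_K),\qquad
h\epsilon_T=\frac12\frac{d}{dt}[1-T^2].
\]
By self-similarity the mean energies are proportional to $t^4$, and $[1-T^2]$
to $t^2$. So $\epsilon\propto t$ and $\epsilon_T\propto1/t$, and both are
positive by (\ref{eq:bulk}) when $\delta$ is small.

After integration in space and averaging over directions, the
K\'arm\'an--Howarth computation \cite{frisch} needs neither isotropy nor
smoothness \cite{kh}. Indeed, the convolution of $v$ with a smooth isotropic
tensor kernel is solenoidal, so testing the momentum equation with it removes
the pressure. The resulting identity involves only the rotational averages of
the correlation tensors, and the classical isotropic algebra applies to these.
With the force $Te_3$ it gives, for longitudinal increments,
\[
\partial_t[(\delta_rv)^2]+\frac{1}{3r^4}\partial_r\big(r^4[(\delta_rv)^3]\big)
=-\frac43h\epsilon+2[\hat r_3\,\delta_rv\,\delta_rT].
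\]
The same test with a scalar kernel gives
$\partial_t[(\delta_rT)^2]+r^{-2}\partial_r(r^2[\delta_rv(\delta_rT)^2])
=-4h\epsilon_T$. All the integrals converge, by confinement. Integration in
$r$ yields
\begin{align}
[(\delta_rv)^3]&=-\frac45h\epsilon r+\frac{3}{r^4}\int_0^r
\Big(2[\hat r_3\,\delta_\rho v\,\delta_\rho T]
-\partial_t[(\delta_\rho v)^2]\Big)\rho^4d\rho, \label{eq:45}\\
[\delta_rv(\delta_rT)^2]&=-\frac43h\epsilon_Tr-\frac1{r^2}\int_0^r
\partial_t[(\delta_\rho T)^2]\,\rho^2d\rho . \label{eq:43}
\end{align}
By self-similarity, $t\partial_t$ acts as $4-2\rho\partial_\rho$ in
(\ref{eq:45}) and as $2-2\rho\partial_\rho$ in (\ref{eq:43}). After an
integration by parts, each remainder at fixed $t$ is bounded by $Cr$ times
second-order structure functions at separations up to $r$. These tend to zero
by continuity, which proves (iii). With (iv), the relative size of the
buoyancy term is at most $(r/h)^{(\zeta_2+\xi_2)/2+o(1)}$. In the Kolmogorov
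case this exponent is $2/3$, so the temperature is passive at small scales, as
assumed in \cite{chertkov} and observed in \cite{bmmv}.

We come to intermittency. By (\ref{eq:reg}), the cascade generated by Lemma 3
has exponents at least $Z_p$. To lower them to the prescribed values we insert
short-lived filaments, with the amplitudes and volume fractions that the
multifractal model \cite{frisch} assigns to each tangent line.

Choose a sequence $p_n$ in which every positive rational occurs along an
arithmetic progression of indices, and let $r_n=2^{-n}$. For each $n\ge n_0$
reserve two separate intervals of length $2n^{-2}$ in $(1,1+\delta/2)$, one
for velocity and one for temperature. Arrange these intervals to accumulate at
a single time.

For the velocity, let $bp+c$ be a tangent to $\zeta$ at $p_n$. Then
$0\le b\le3/7$ and $0\le c\le2$. Put $c'=0$ if $b\ge1/5$, and
$c'=(1-b)\vartheta$ otherwise. In the second case
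$c\ge\zeta_3-3b>\vartheta$, so always $c'\le c$. Let $\varphi(x_2,z)$ be the
$x_2$ derivative of a nonzero bump in the unit disc. Let $\varphi_n$ be a sum
of translates of $\varphi(\cdot/r_n)$, lying in $|z|<\alpha/4$ with centers at
least $4r_n$ apart. We take their number comparable to $r_n^{c-c'-2}$, and add
to $V$ the jets
\begin{equation}
n^{-1}r_n^b\,\chi_n(t)\,\varphi_n(x_2,z)\,e_1 .
\label{eq:burst}
\end{equation}
Here $\chi_n$ is a rescaled cutoff of duration $n^{-2}r_n^{c'}$, equal to one
on the middle half. For the temperature do the same with $\xi$ in place of
$\zeta$ and $e_4$ in place of $e_1$.

These fields produce no advection term. The residual consists of the
$\dot\chi_n$ term and, for temperature, the buoyancy. Both are multiples of
$\varphi_n$, which is $\partial_2$ of a field of size $r_n$. Hence
$\|R\|_{C/r_n}\le Cn\,r_n^{1+b-c'}$. Since $n\le CL$, slicing gives gaps with
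\[
\omega=Cr_n^{b-1},\qquad\lambda=C/r_n,\qquad a=B\,r_n^{(1+b-c')/2}.
\]
They satisfy (\ref{eq:gap2}). Indeed, $c'\le(1-b)\vartheta$ gives
$a\le Ca\lambda/\omega\le CB\omega^{-\gamma}$, and $b\le3/7$ gives
$a\ge\omega^{-2}$.

Their weights are summable over $n$ whenever $p\sigma<Z_p$. If $b\ge1/5$, then
$a^{1-\sigma}\omega^\sigma\le CB\,r_n^{(3-7\sigma)/5}$, and $\sigma<3/7$. If
$b<1/5$, the duration is at most $C\omega^{-\vartheta}$, so the total weight
is at most $CB^p\omega^{-\vartheta-\gamma p(1-\sigma)+p\sigma}$. This exponent
is negative, as in (\ref{eq:ratio}), and $\omega\ge r_n^{-4/5}$. Thus
(\ref{eq:reg}) holds. The amplitudes tend to zero as $n\to\infty$, so $U$ is
continuous, and hence a weak solution, across the accumulation time. For large
$n_0$ the additions are as small as was required for (\ref{eq:bulk}).

By self-similarity it suffices to prove (iv) at $t=1$. We treat the velocity;
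the temperature is handled in the same way. Every tangent lies above $\zeta$.
The jets (\ref{eq:burst}) therefore contribute at most
\[
C\sum_nr_n^{\zeta_p}\min(1,r/r_n)^p\le Cr^{\zeta_p}
\]
to the $p$th moment, where we used $0<\zeta_p<p$. The fingers and the harmonic
exterior contribute $O(r^p)$. By (\ref{eq:reg}), the correction $U-V$
contributes at most $r^{Z_p+o(1)}$. This proves the upper bound.

For the lower bound let $p$ be rational. Given a small $r$, choose $n$ with
$p_n=p$ and $4r\le r_n\le C_pr$. Consider the times where $\chi_n=1$ and
separations between $r$ and $4r$. The longitudinal increment of
(\ref{eq:burst}) is then at least $r_n^b/(C_pn)$, for a fixed fraction of
directions and on a volume at least $r_n^{c-c'}/C_p$. By (\ref{eq:close}),
$|U-V|\lesssim B\,r_n^b\omega^{-\gamma}$, which is negligible in comparison.
Hence
\[
\langle|\delta_rv|^p\rangle\ge C_p^{-1}n^{-2-p}\,r_n^{bp+c}
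=r^{\zeta_p+o(1)} .
\]
By H\"older's inequality, $\ln\langle|\delta_rv|^p\rangle/\ln r$ is concave in
$p$. Its convergence at rational $p$ therefore implies convergence at all
$p>0$, and (iv) follows.

In the Kolmogorov case every filament has $b=1/3$, so $V$ is bounded in
$C^{1/3}$. The quantity $a^{1-\sigma}\omega^\sigma$ is bounded on the initial
gaps, so (\ref{eq:holder}) and rescaling give (v). This completes the proof of
the theorem.

Finally we consider heat transport. For reference values $\nu$ and $\kappa$ of
viscosity and diffusivity, define as in \cite{bmmv}
$Nu=1+\langle v_3T\rangle h/(\kappa\theta_0)$,
$Re=\langle|v|^2\rangle^{1/2}h/\nu$, $Ra=Agh^3/(\nu\kappa)$ and
$Pr=\nu/\kappa$. Since $h\langle v_3T\rangle=4E_P/t$ and
$h\langle|v|^2\rangle=2E_K$, statement (ii) gives
\begin{equation}
Nu-1=C_1\,(Ra\,Pr)^{1/2},\qquad Re=C_2\,(Ra/Pr)^{1/2},
\end{equation}
where $C_1\to\sqrt\alpha/6$ and $C_2\to\sqrt{\alpha/(6(1-\Theta))}$ as
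$\delta_0\to0$. These are the ultimate-state laws \cite{kraichnan}, from which
$\nu$ and $\kappa$ cancel. The limiting prefactors do not involve $\zeta_p$ or
$\xi_p$. Mixing layers can thus agree to any accuracy in growth, mixing,
dissipation and heat flux, and still differ in intermittency. An explanation
of the agreement between RT and Navier--Stokes exponents found in \cite{bmmv}
must use a further selection principle, such as local dissipation, vanishing
viscosity or stability under noise.

\end{document}
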